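# Latin squares without transversals are nearly cyclic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ryser conjectured in 1967 that every Latin square of odd order has a transversal. We prove a structure theorem for all large Latin squares with no transversal. Outside at most $n^{1/3}$ rows, columns and symbols, such a square either has Maillet's block pattern, which forces $n$ to be even, or can be renumbered so that $L(i,j)\equiv i+j+O(n^{2/3+\varepsilon})\pmod n$. So Ryser's conjecture holds for every large Latin square that is not close to the cyclic group in this sense. For most even $n$ we also determine, on the exponential scale, the proportion of Latin squares with no transversal.

## 1. Introduction

We regard a Latin square $L$ of order $n$ as a 3-partite 3-graph. Its vertex set $V=V_1\cup V_2\cup V_3$ consists of $n$ rows, $n$ columns and $n$ symbols. Any two vertices in different parts lie in exactly one edge, or *cell*. A *transversal* is a perfect matching.

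Keevash and Mycroft [KM] showed that, under suitable degree conditions, perfect matchings in dense hypergraphs are governed by space barriers and divisibility barriers. They open with two motivating problems beyond the reach of that theory. One is the existence of designs, since settled by Keevash. The other is Ryser's conjecture, which is open.

**Previous results.** Keevash, Pokrovskiy, Sudakov and Yepremyan [KPSY] found $n-O(\log n/\log\log n)$ disjoint cells in every Latin square. Montgomery [M2] improved this to $n-1$ for large $n$. Full transversals are known for particular classes:

- group tables satisfying the Hall–Paige condition (Wilcox, Evans and Bray; see also [EMM1, MP]);
- almost all Latin squares (Kwan [Kw]);
- squares for which an associated Markov chain has spectral gap close to $1$ (Eberhard, Manners and Mrazović [EMM2]).

Squares of even order with no transversal were constructed by Euler, by Maillet (see [W]), and by Cavenagh and Wanless [CW]. To my knowledge, no structure theorem for general transversal-free squares was known.

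**New results.** Write $\mathbb T=\mathbb R/\mathbb Z$, and let $|x|$ be the distance from $x\in\mathbb T$ to $0$. For a function $g$ on vertices, put $g(S)=\sum_{v\in S}g(v)$.

**Theorem 1.** *Let $\varepsilon>0$ and let $n$ be sufficiently large. Let $L$ be a Latin square of order $n$ with no transversal. Then there is a set $Z$ of at most $n^{1/3}$ vertices for which one of the following holds.*

*(a) The order $n$ is even. If $m$ is the largest power of $2$ dividing $n$, there is a map $f:V\to\mathbb Z_m$, taking each value $n/m$ times on each part, with $f(e)=0$ for every cell $e$ avoiding $Z$.*

*(b) There are maps $\theta:V\to\mathbb T$ and $f:V\to\mathbb Z_n$, with $f$ bijective on each part, such that*

- *$|\theta(v)-f(v)/n|\le n^{-1/3+\varepsilon}$ for every vertex $v$;*
- *$|\theta(e)|\le n^{-1/3+\varepsilon}$ for every cell $e$ avoiding $Z$;*
- *$|\theta(e)|\le(\log n)^{15}/n$ for every cell $e$ avoiding a certain set of at most $n/\log n$ vertices.*

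With $Z=\emptyset$, alternative (a) is Maillet's construction. Such a square has no transversal because $f(V)=m/2\ne0$. In alternative (b), $L$ is an approximate addition table of the circle.

**Corollary 2.** *A Latin square of large odd order $n$ has a transversal, unless its rows, columns and symbols can be numbered so that*
$$L(i,j)\equiv i+j+O(n^{2/3+\varepsilon})\pmod n$$
*for every cell avoiding a set of at most $n^{1/3}$ rows, columns and symbols.*

**Corollary 3.** *Let $p_n$ be the proportion of Latin squares of order $n$ with no transversal, and let $m$ be the largest power of $2$ dividing $n$. If $2\le m\le n^{1/3-\varepsilon}$, then $p_n=m^{-(1+o(1))n^2}$. If $n$ is odd, then $p_n\le n^{-(1/3-o(1))n^2}$.*

Consider the following Markov chain on $V_1\times V_2$ (compare [EMM2]). From $(r,c)$, choose a uniformly random symbol $s$ and move to $(r',c')$, where $\{r,c',s\}$ and $\{r',c,s\}$ are cells.

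**Corollary 4.** *If $n$ is large and the second largest eigenvalue of this chain is at most $1-n^{-2/3+\varepsilon}$, then $L$ has a transversal.*

We do not prove Ryser's conjecture in full: squares of odd order satisfying (b) remain. Section 7 gives an example showing that they can behave quite differently.

**Method and credits.** After few vertices are deleted, every remaining cell has many absorbers (Section 3). This lets us use short integer combinations of cells, with arbitrary signs and multiplicities, inside an absorbing structure. Either all the lattice vectors we need are short combinations, or Fourier analysis produces the circle (Section 4). Kneser's theorem then lets us cover the deleted vertices so that the remaining set lies in the lattice (Section 5).

The closed-walk count in Section 3 adapts an argument of Janzer [J]. Our use of link pairs extends Montgomery's use of edges of an "identity colour" [M2], and we use his distributive absorption [M1]. Section 4 is in the spirit of Banaszczyk's transference theorems.

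**Quoted results.** Besides Hall's theorem, Chernoff's bound and the divisor bound, the proof of Theorem 1 uses the following.

**(K)** (Kneser; see [TV].) Let $J_1,\dots,J_k$ be nonempty subsets of a finite abelian group, and let $H$ be the stabiliser of their sumset. Then
$$|J_1+\dots+J_k|\ge\sum_i|J_i+H|-(k-1)|H|.$$

**(MR)** (Molloy and Reed [MR].) A linear 3-graph of maximum degree $\Delta$ has chromatic index at most $\Delta+O(\Delta^{2/3}\log^4\Delta)$.

**(M)** (Montgomery [M1].) For every sufficiently large $h$ there is a bipartite graph of maximum degree at most $100$, with sides $I$ and $J\sqcup J'$, where $|I|=3h$ and $|J|=|J'|=2h$, with the following property. For every $J''\subseteq J'$ of size $h$, there is a perfect matching between $I$ and $J\cup J''$.

Throughout, $0<\varepsilon<1/10$ is fixed and $n$ is large.

## 2. Sums of cells

We identify vertices and sets of vertices with their indicator vectors in $\mathbb Z^V$. A vector is *balanced* if its sums over the three parts are equal. A set is *matchable* if it is a disjoint union of cells. A *link pair* of $v$ is a set $e\setminus\{v\}$, where $e$ is a cell containing $v$. The $n$ link pairs of $v$ are pairwise disjoint.

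Fix $Z\subseteq V$ with $|Z|\le n/100$. Let $\Lambda(Z)$ be the group generated by the cells avoiding $Z$. Write $\xi\sim_t\xi'$ if $\xi-\xi'$ is a signed sum of at most $t$ such cells. A *difference in $V_i$* is a vector $u-u'$ with $u,u'\in V_i\setminus Z$.

**Lemma 5.**

1. *Let $d$ be a difference in $V_i$ and let $j\ne i$. There is a bijection $w\mapsto w'$ of $V_j$ such that, for all but $3|Z|$ vertices $w$, the vector $w'-w$ is a difference and $d\sim_2w'-w$.*
2. *For any differences $d,d'$ and any $j$, there is a difference $d''$ in $V_j$ with $d+d'\sim_8d''$.*
3. *Every balanced $\xi\in\mathbb Z^{V\setminus Z}$ satisfies $\xi\sim_{O(\|\xi\|_1)}d$ for some difference $d$.*
4. *There is $X\subseteq V\setminus Z$ with $|X|=O(\log n)$ such that every $v\notin Z$ satisfies $v\sim_{O(\log n)}a(v)$ for some $a(v)\in\mathbb Z^X$.*

*Proof.* (1) Write $d=u-u'$. Given $w$, define $x$ and $w'$ by requiring $\{u,x,w\}$ and $\{u',x,w'\}$ to be cells. The maps $w\mapsto x\mapsto w'$ are bijections. So $w,x,w'\notin Z$ for all but $3|Z|$ choices of $w$. Now subtract the two cells.

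(2) Using (1), move $d$ and $d'$ out of $V_j$ if necessary. Then apply (1) to $d$ and to $-d'$ with the same $w\in V_j$, and subtract.

(3) Fix a cell $\{o_1,o_2,o_3\}$ avoiding $Z$, with $o_i\in V_i$. After subtracting a multiple of this cell, $\xi$ is a sum of $\|\xi\|_1$ differences $\pm(v-o_i)$. Apply (2) repeatedly.

(4) If $\{v,w,x\}$ is a cell avoiding $Z$, call $w$ the $x$-neighbour of $v$. Then $w\sim_1-v-x$.

Let $\{i,j\}=\{1,2\}$, let $S\subseteq V_i\setminus Z$, and let $S'\subseteq V_j$ have size at most $0.6n$. Each $v\in S$ has an $x$-neighbour outside $S'$ for at least $n/3$ symbols $x$. Hence some $x$ gives $S$ at least $|S|/3$ neighbours outside $S'$. It follows that six symbols suffice to give $S$ at least $\min(2|S|,0.6n)$ neighbours.

Start from one row outside $Z$ and iterate. In $O(\log n)$ rounds we reach $0.6n$ rows and $0.6n$ columns. Let $X$ consist of the starting row and the symbols used. Every vertex reached has the required representation.

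Every symbol outside $Z$ lies in a cell with a reached row and a reached column, so it has one too. Finally, every row outside $Z$ lies in a cell with a reached column and a symbol outside $Z$. Columns are treated in the same way. ∎

## 3. Absorbers

A *frame* over a cell $e=\{v_1,v_2,v_3\}$, with $v_i\in V_i$, is a triple $(P_1,P_2,P_3)$ in which $P_i$ is a link pair of $v_i$. There are $n^3$ frames over $e$.

Put $\ell=\lceil3\log_2n\rceil+1$ and $P=P_1\cup P_2\cup P_3$. An *absorber* for the frame is a set $W$ of at most $12\ell$ vertices, disjoint from $P$, such that both $W$ and $W\cup P$ are matchable. The frame is *$(N,Z)$-good* if

- its three pairs are disjoint from each other and from $Z$, and
- for every set $F$ of at most $N$ vertices, it has an absorber avoiding $F\cup Z$.

Let $\eta=10^{-10}$.

**Lemma 6.** *For $1\le N\le n/\log^4n$ there is a set $Z$ of $O(N\log^3n)$ vertices such that, over every cell avoiding $Z$, all but at most $\eta n^3$ frames are $(N,Z)$-good.*

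*Proof.* Start with $Z=\emptyset$. While some cell avoiding $Z$ violates the conclusion, add its vertices to $Z$. Let $m=\lceil C\ell^3N\rceil$, where $C$ is a large constant, and note that $m=o(n)$. Suppose for a contradiction that the process selects $m$ cells $e_1,\dots,e_m$. These cells are pairwise disjoint.

For each $i$, consider the frames over $e_i$ that were not good when $e_i$ was selected. Discard those whose pairs meet each other or meet $e_1\cup\dots\cup e_m$. At least $\eta n^3/2$ remain. Each remaining frame $g$ has a set $F(g)$ of at most $N$ vertices such that no absorber for $g$ avoids $F(g)\cup e_1\cup\dots\cup e_{i-1}$. Call $e_i$ the *host* of $g$. Let $F^+(g)$ be the union of $F(g)$, the host and the three pairs.

**An auxiliary graph.** The pair $P_j$ has one vertex in $V_{j+1}$ and one in $V_{j+2}$, with indices modulo $3$. Let $\alpha(g)$ consist of the three vertices of the first kind, and $\beta(g)$ of the three of the second kind. Each of these triples has one vertex in each part.

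Form a bipartite graph whose two sides are copies of $V_1\times V_2\times V_3$, with an edge $\alpha(g)\beta(g)$ for each remaining frame $g$. We call its vertices *nodes*. A host and one end determine an edge. By the Latin property, the edges at a given node have pairwise disjoint hosts and pairwise disjoint other ends. In particular, the maximum degree is at most $m$.

Let $B$ be the adjacency matrix and put $h_k=\operatorname{tr}B^{2k}$. The average degree is at least $\eta m/2$, so $h_\ell\ge(\eta m/2)^{2\ell}$. Hölder's inequality gives
$$h_{\ell-1}\le(2n^3)^{1/\ell}h_\ell^{1-1/\ell}\le\frac{8h_\ell}{(\eta m)^2}.\tag{1}$$

Call a closed walk of length $2\ell$ *clean* if, for the edge $g$ in each position, $F^+(g)$ avoids the hosts in all other positions, and avoids the nodes in all positions other than the two ends of $g$. We claim that a clean walk exists.

Up to one of $4\ell$ rotations and reflections, a walk that is not clean consists of

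- an edge $g$ from a node $x$ to a node $x'$,
- a walk $p$ of length $\ell$ from $x$ to a node $y$, and
- a walk of length $\ell-1$ from $x'$ to $y$,

where $x'$ or the host of $g$ meets $F^+(g')$ for some edge $g'$ of $p$. Call such a pair $(g,p)$ *conflicting*. Each $p$ is in at most $2\ell(N+9)$ conflicting pairs. Summing over conflicting pairs and using Cauchy–Schwarz,
$$\begin{aligned}
\sum B^{\ell-1}(x',y)
&\le\Big(\sum B^\ell(x,y)\Big)^{1/2}\Big(\sum\frac{B^{\ell-1}(x',y)^2}{B^\ell(x,y)}\Big)^{1/2}\\
&\le\big(2\ell(N+9)h_\ell\big)^{1/2}(mh_{\ell-1})^{1/2}.
\end{aligned}$$
By (1), the number of walks that are not clean is $O\big(\eta^{-1}\sqrt{\ell^3N/m}\big)h_\ell$. For large $C$ this is less than $h_\ell$, which proves the claim.

**Extracting an absorber.** All nodes and hosts of a clean walk are pairwise disjoint. Let $g$ be the edge of the walk whose host $e_i$ has the least index. Deleting $g$ leaves a path $g_1,\dots,g_{2\ell-1}$. Let $W$ be the union of the hosts and the interior nodes of this path.

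Each host is a cell. Its union with the two ends of its edge is also matchable, by the three cells $\{v_j\}\cup P_j$. Use the second option for the even-numbered edges and the first for the odd-numbered edges. This matches $W$. The opposite choice matches $W\cup\alpha(g)\cup\beta(g)$.

So $W$ is an absorber for $g$ avoiding $F(g)\cup e_1\cup\dots\cup e_{i-1}$, a contradiction. ∎

## 4. Long sums force a circle

Put
$$N_0=n^{1/3-\varepsilon/2},\qquad N_1=n/\log^5n.$$
Apply Lemma 6 with $N_0$ and with $N_1$, obtaining sets $Z_0$ and $Z'$ respectively. Put $Z_1=Z_0\cup Z'$ and $\Lambda=\Lambda(Z_0)$. Then $|Z_0|=O(N_0\log^3n)$ and $|Z_1|=O(n/\log^2n)$. The set $Z$ in Theorem 1 will be $Z_0$.

A cell avoiding $Z_1$ is *cheap* and has cost $1/N_1$. Any other cell avoiding $Z_0$ is *dear* and has cost $1/N_0$. Let $\|\xi\|$ be the least total cost of a signed sum of these cells equal to $\xi$, with $\|\xi\|=\infty$ for $\xi\notin\Lambda$. This function is symmetric and satisfies the triangle inequality.

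Apply Lemma 5(4) to $Z_1$, obtaining $X$ and the vectors $a(v)$. For $v\in Z_1\setminus Z_0$, choose a cell $\{v,u,w\}$ with $u,w\notin Z_1$, and set $a(v)=-a(u)-a(w)$. Extend $a$ linearly. Then
$$\|v-a(v)\|=\begin{cases}O(\log n/N_1)&\text{if }v\notin Z_1,\\O(1/N_0)&\text{if }v\in Z_1\setminus Z_0.\end{cases}\tag{2}$$

**Lemma 7.** *Suppose that $u,u'\notin Z_1$ lie in the same part and $\log^{-4}n<\|u-u'\|<\infty$. Then alternative (b) holds.*

*Proof.* **Step 1: an approximate character.** Put $\rho=\frac12\log^{-4}n$ and $\xi_0=a(u-u')$. By (2), $\|\xi_0\|\ge\rho$.

At most $(2nt+1)^{|X|}$ vectors $\xi\in\mathbb Z^X$ have $\|\xi\|\le t$. Since $|X|=O(\log n)$,
$$K:=\sum_{\xi\in\mathbb Z^X}e^{-\|\xi\|}\le e^{O(\log^2n)}.$$
Choose an even integer $k=O(\log^2n)$ with $2^k\ge100K$. Then choose $\beta=O(\log^8n)$ with $\beta\ge2$ and
$$e^{-\beta\rho/2}K^k\le\frac1{100K}.$$

Let $\psi$ be the probability measure on $\mathbb Z^X$ proportional to $e^{-\beta\|\xi\|}$. Under $\psi$, the mean of $e^{\beta\|\xi\|/2}$ is at most $K$. By Markov's inequality, a sum of at most $k$ independent samples has norm at least $\rho$ with probability at most $1/(100K)$. Also, at most $2K$ vectors of $\mathbb Z^X$ have norm less than $\rho$. Hence, using symmetry and Cauchy–Schwarz,
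$$\psi^{*k}(\xi_0)\le\frac1{100K},\qquad\psi^{*k}(0)=\sum_\xi\psi^{*k/2}(\xi)^2\ge\frac1{4K}.$$

The Fourier transform $\widehat\psi$ is real. Fourier inversion gives
$$\int_{\mathbb T^X}\widehat\psi(\tau)^k\Big(\cos(2\pi\tau\cdot\xi_0)-\frac12\Big)\,d\tau<-\frac1{10K}.$$
The points with $|\widehat\psi(\tau)|\le1/2$ contribute at least $-\frac32\,2^{-k}>-1/(10K)$. So there is a point $\tau$ with $|\widehat\psi(\tau)|>1/2$ and $|\tau\cdot\xi_0|>1/6$.

Let $\zeta\in\mathbb Z^X$ satisfy $\beta\|\zeta\|\le1$. Then $|\psi(\xi-\zeta)-\psi(\xi)|\le2\beta\|\zeta\|\psi(\xi)$ for every $\xi$. Therefore
$$|1-e^{2\pi i\tau\cdot\zeta}|\,|\widehat\psi(\tau)|\le2\beta\|\zeta\|,$$
which gives $|\tau\cdot\zeta|\le\beta\|\zeta\|$.

Define $\theta(v)=\tau\cdot a(v)$ for $v\notin Z_0$, and $\theta=0$ on $Z_0$. By (2), cheap cells satisfy $|\theta(e)|=O(\log^{14}n/n)$. All cells avoiding $Z_0$ satisfy $|\theta(e)|\le\delta$, where $\delta=C\log^8n/N_0$ for a constant $C$. Moreover
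$$|\theta(u)-\theta(u')|>1/6.\tag{3}$$

**Step 2: equidistribution.** We now apply Lemma 5 with $Z_0$. Let $S\subseteq\mathbb T$ be the set of values of $\theta$ on differences, and put $\gamma=8\delta$. Then $0\in S=-S$. By Lemma 5(2), the sum of any two elements of $S$ is within $\gamma$ of an element of $S$.

We claim that some $s\in S$ has $10\gamma<|s|\le100\gamma$. Suppose not. Then any two elements of $S$ are at distance at most $11\gamma$ or more than $99\gamma$. So being within $11\gamma$ is an equivalence relation on $S$.

Define $[s]+[s']$ to be the class of any element of $S$ within $\gamma$ of $s+s'$. Different choices give elements within $24\gamma$ of each other, so this is well defined. The two bracketings of a triple sum give elements within $4\gamma$ of each other. Thus the classes form an abelian group.

Fix a cell $\{o_1,o_2,o_3\}$ avoiding $Z_0$. Map each $v\in V_i\setminus Z_0$ to $[\theta(v)-\theta(o_i)]$, and extend linearly. The image of a cell avoiding $Z_0$ has a representative within $2\gamma+2\delta$ of zero, so it is $[0]$. Hence the map vanishes on $\Lambda$. Since $u-u'\in\Lambda$, this contradicts (3), and the claim follows.

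Add $s$ repeatedly using Lemma 5(2). Each step moves in the same direction by between $9\gamma$ and $101\gamma$. So every $t\in\mathbb T$ is within $101\gamma$ of $\theta(d)$ for some difference $d$, which may be taken in any prescribed part.

By Lemma 5(1), for every $j$ and $t$ there is therefore a bijection of $V_j$ that adds $t$ to $\theta$, up to an error of $102\gamma$, at all but $3|Z_0|$ vertices. Averaging over $t$ shows that, for every arc $I$,
$$|\{v\in V_j:\theta(v)\in I\}|\le n\,(\operatorname{length}(I)+204\gamma)+3|Z_0|.$$
Applied to the complementary arc, this gives a matching lower bound.

Number each part in increasing order of $\theta\in[0,1)$. The resulting map $f$ satisfies $|\theta(v)-f(v)/n|=O(\gamma)$. Since $\gamma=o(n^{-1/3+\varepsilon})$, alternative (b) holds. ∎

## 5. Covering the exceptional vertices

Put $z=\lceil n^{1/3-\varepsilon/4}\rceil$.

**Lemma 8.** *Let $Z$ and $F$ be disjoint sets with $|Z|+|F|\le z$, and suppose that alternative (a) fails for $Z$. Then there is a matching $M$ of $|Z|$ cells that covers $Z$, avoids $F$, and satisfies $V\setminus V(M)\in\Lambda(Z)$.*

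*Proof.* Fix a cell $\{o_1,o_2,o_3\}$ avoiding $Z$. For $v\in V_i\setminus Z$, let $\phi(v)$ be the class of $v-o_i$ modulo $\Lambda(Z)$. Let $A$ be the group generated by these classes.

By Lemma 5(2), every element of $A$ is represented by a difference in any prescribed part. So $|A|\le n^2$. Cells avoiding $Z$ have $\phi(e)=0$. A balanced set $S\subseteq V\setminus Z$ lies in $\Lambda(Z)$ exactly when $\phi(S)=0$.

For $v\in Z$, let $\mathcal C_v$ be the set of cells containing $v$ whose other two vertices lie outside $Z\cup F$. Then $|\mathcal C_v|\ge n-z$. The *value* of $e\in\mathcal C_v$ is $-\phi(e\setminus\{v\})$. A *cover* is a choice of pairwise disjoint cells $e_v\in\mathcal C_v$, one for each $v\in Z$. Its value is the sum of their values. We need a cover of value
$$t=-\phi(V\setminus Z).$$

**Step 1: an averaging identity.** For $v\in Z$, let $p_v$ be the distribution of the value of a uniformly random cell of $\mathcal C_v$. For $v\notin Z$, let $p_v$ be the point mass at $\phi(v)$. We claim that, for each $i$,
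$$\sum_{b\in A}\Big|\sum_{v\in V_i}p_v(b)-\frac n{|A|}\Big|=O(z^2/n).\tag{4}$$

Let $\mu_i(b)$ count the vertices $v\in V_i\setminus Z$ with $\phi(v)=b$. By Lemma 5(1), $\mu_i$ is within $6z$ in $\ell_1$ of each of its translates. Averaging over translates, $\mu_i$ is a constant plus a function $d_i$ with sum zero and $\|d_i\|_1\le6z$.

By symmetry take $i=1$. Give each cell whose column $c$ and symbol $s$ lie outside $Z$ the value $-\phi(c)-\phi(s)$. The number of these cells with value $b$ is $g(b)=(\mu_2*\mu_3)(-b)$. Since $\mu_2*\mu_3$ is a constant plus $d_2*d_3$, the function $g$ is within $36z^2$ in $\ell_1$ of a constant.

Put $n'=n-|Z\cap(V_2\cup V_3)|$. A row $v$ contains $n'+k_v$ of these cells, where $k_v$ counts its cells with both column and symbol in $Z$. We have $\sum_vk_v\le z^2$. If $v\notin Z$, all these cells have value $\phi(v)$. If $v\in Z$, all but at most $z$ of them lie in $\mathcal C_v$. Hence
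$$\Big\|g-n'\sum_{v\in V_1}p_v\Big\|_1=O(z^2).$$
Since $\sum_{v\in V_1}p_v$ has total mass $n$, (4) follows. The same estimate holds in every quotient of $A$.

**Step 2: a cover in a quotient.**

*Claim. Let $H\le A$ have index at most $z\log n$, or index dividing $n$. Let $F'\subseteq V\setminus Z$ have size at most $z^2n^{\varepsilon/2}$. Then some cover avoids $F'$ and has value in $t+H$.*

Work in $A/H$. For $v\in Z$, let $J_v$ be the set of values taken by more than $2z$ cells of $\mathcal C_v$ that avoid $F'$. For $v\notin Z$, let $J_v=\{\phi(v)\}$. Any selection of values from these sets can be realised greedily by a cover avoiding $F'$. So it suffices to prove that $0\in\Sigma:=\sum_{v\in V}J_v$.

We first check that
$$\sum_v\big(1-p_v(J_v)\big)=o(1).\tag{5}$$
If the index is at most $z\log n$, the left side is $O\big(z(|F'|+z^2\log n)/n\big)=o(1)$.

Suppose instead that the index divides $n$. Then $n/|A/H|-\mu_i$ is integer-valued, and by (4) it is within $o(1)$ in $\ell_1$ of $\sum_{v\in Z\cap V_i}p_v$. Its support therefore has at most $z$ elements and carries all but $o(1)$ of the mass of that sum. The same count then gives (5).

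Condition each $p_v$ on $J_v$. By (5), estimate (4) still holds with error $o(1)$. Let $B$ be the quotient of $A/H$ by the stabiliser of $\Sigma$, and let $\bar J_v$ be the image of $J_v$ in $B$. By (K),
$$\sum_{v\in V}(|\bar J_v|-1)<|B|.\tag{6}$$

Suppose that $|B|$ does not divide $n$. Then $n/|B|$ is at distance at least $1/|B|$ from every integer. So for each $i$, the sum $\sum_{v\in V_i}p_v(b)$ is an integer for only $o(|B|)$ elements $b\in B$. Every other $b$ lies in a set $\bar J_v$ with $v\in V_i$ and $|\bar J_v|\ge2$. Each part thus contributes at least $(1/2-o(1))|B|$ to the left side of (6), a contradiction.

So $|B|$ divides $n$. For any $U\subseteq V_i$, estimate (4) gives
$$|U|\le\frac n{|B|}\Big|\bigcup_{v\in U}\bar J_v\Big|+o(1).$$
By integrality the error term can be dropped. Hall's theorem now gives a choice $f(v)\in\bar J_v$ that takes each value $n/|B|$ times on each part. Then
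$$f(V)=\frac{3n}{|B|}\sum_{b\in B}b.$$

This is zero unless $n/|B|$ is odd and the Sylow 2-subgroup of $B$ is cyclic and nontrivial. In that case, projecting $f$ onto this subgroup gives alternative (a), contrary to assumption. Hence $f(V)=0$. Since $\Sigma$ is a union of cosets of its stabiliser, $0\in\Sigma$. This proves the claim.

**Step 3: large groups.** The claim with $H=0$ proves the lemma unless $|A|>z\log n$ and $|A|$ does not divide $n$. Assume both.

Since $\mu_i$ is integer-valued, (4) shows that all but $o(|A|)$ elements $b\in A$ satisfy
$$\sum_{v\in Z\cap V_i}p_v(b)\ge\frac1{2|A|}.$$
For each such $i$ and $b$, *mark* exactly $s=\lceil n/(3|A|)\rceil$ cells of value $b$ in $\bigcup_{v\in Z\cap V_i}\mathcal C_v$. Let $sw_v$ be the number of marked cells in $\mathcal C_v$. These cells take each value at most $s$ times, so they take at least $w_v$ distinct values. Also
$$w_v\le|A|,\qquad\sum_{v\in Z}w_v=(3-o(1))|A|.$$

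Suppose that three vertices have $w_v\ge0.8|A|$. Cover the other vertices of $Z$ greedily. At each of the three, retain one marked cell of each value. At least $0.8\cdot0.6\,|A|^2$ triples of retained cells bring the total value to $t$. In only $O(z|A|)$ of them does a cell meet another cell of the triple or an earlier cell. Since $|A|>z\log n$, we obtain the required cover.

Otherwise, set aside the vertices with $w_v<|A|/(100z)$. At least three vertices remain. If their number is odd, set aside one more with $w_v<0.8|A|$. The weights of the rest sum to at least $2.18|A|$. Split these vertices into pairs. The pairs, together with the single vertices set aside, partition $Z$ into *blocks*.

Call $b\in A$ *robust* for a pair $\{u,v\}$ if, for every set of at most $2z$ vertices outside $Z$, there are disjoint marked cells at $u$ and $v$ that avoid this set and have values summing to $b$.

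Suppose $w_u\ge w_v$. There are $s^2w_uw_v$ choices of a marked cell at $u$ and a marked cell at $v$. In at most $2sw_v$ of these the two cells meet. A sum that is not robust arises from at most $4zs$ disjoint choices. Since $s|A|\ge n/3$ and $z^3=o(n)$,
$$2sw_v+4zs|A|=o(s^2w_uw_v).$$
Any one sum arises from at most $s^2w_v$ choices. So the pair has at least $(1-o(1))w_u$ robust sums. The numbers of robust sums of all the pairs therefore total at least $1.08|A|$.

We now build a family of covers that are pairwise disjoint outside $Z$, starting from any one cover. For a block $G$, let $J_G$ consist of its robust sums, if it is a pair, together with the total value of its cells in each cover of the family. Put $\Sigma'=\sum_GJ_G$.

Every element of $\Sigma'$ is the value of a cover. Indeed, first take the cells required from the family, and then realise the robust sums greedily.

Let $H$ be the stabiliser of $\Sigma'$. By (K), $|A|\ge1.08|A|-z|H|$, so $H$ has index at most $13z$. If $t\notin\Sigma'$, use the claim to add to the family a cover with value in $t+H$. This coset is disjoint from $\Sigma'$, so $\Sigma'$ grows strictly.

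At every stage, $|\Sigma'|/|A|$ is a fraction whose denominator divides $|A|$ and is at most $13z$. By the divisor bound there are at most $zn^{o(1)}$ such fractions. So the family never uses more than $z^2n^{o(1)}$ vertices, and the claim always applies. The process therefore ends with $t\in\Sigma'$. ∎

## 6. Proof of Theorem 1

We need one standard approximate result.

**Lemma 9.** *If $R\subseteq V$ is balanced and $k:=|V\setminus R|\le n/100$, then $L[R]$ has a matching covering all but $n^{0.7}$ vertices of $R$.*

*Proof.* Let $E$ be the space of real functions on $R$ with sum zero on each part. Let $\Pi$ be the projection onto $E$ that subtracts the mean on each part. For $g\in E$, put $(Dg)(v)=\sum_{e\ni v}g(e)$, summed over cells of $L[R]$.

Each $v\in R$ has degree $d(v)\ge n-k$ in $L[R]$. It shares a cell of $L[R]$ with all but at most $k$ vertices of $R$ in the other two parts. Hence $\|Dg-ng\|_\infty\le2k\|g\|_\infty$, and so $\|\Pi Dg-ng\|_\infty\le4k\|g\|_\infty$.

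Thus $\Pi D$ is invertible on $E$. The solution of $\Pi Dg=-\Pi d$ satisfies $\|g\|_\infty\le2k/n\le1/50$. With the weights $1+g(e)\in[0.9,1.1]$, the weighted degree is constant on each part. The three constants agree because $R$ is balanced.

Keep each cell independently with probability half its weight. By Chernoff's bound, some outcome has all degrees within $n^{0.6}$ of a common value $\Theta(n)$. The largest colour class given by (MR) is the required matching. ∎

Now suppose that neither (a) nor (b) holds with $Z=Z_0$. We construct a transversal.

By Lemma 7, and Lemma 5(3) applied to $Z_1$,
$$\|\xi\|\le2\log^{-4}n\quad\text{whenever }\xi\in\Lambda\cap\mathbb Z^{V\setminus Z_1}\text{ and }\|\xi\|_1\le n^{0.95}.\tag{7}$$

Choose a set $Y\subseteq V\setminus(Z_1\cup X)$ of size at most $4n^{0.9}$ that contains at least $n^{0.8}/2$ link pairs of every vertex. By Chernoff's bound, a random subset of density $n^{-0.1}$ will do.

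### A template

**Lemma 10.** *There are a 3-graph $T$ of maximum degree at most $101$ and a map $\pi:V(T)\to V\setminus Z_0$ with the following properties.*

1. *Every edge of $T$ maps onto a cell. The total cost of these cells, counted with multiplicity, is $O(\log^{-2}n)$.*
2. *$V(T)=U\sqcup\{y^*:y\in Y\}$ for some set $U$, where $\pi(y^*)=y$.*
3. *For every $Y'\subseteq Y$ with $Y'\in\Lambda$, some matching of $T$ has vertex set $U\cup\{y^*:y\in Y'\}$.*

*Proof.* Let $\mathcal S=\{a(Y'):Y'\subseteq Y,\ Y'\in\Lambda\}$. Its elements lie in $\Lambda\cap\mathbb Z^X$ and have $\ell_1$-norm at most $n^{0.95}$.

Choose a maximal subset $\mathcal D\subseteq\mathcal S$ whose subset sums are all distinct. Then $2^{|\mathcal D|}\le(2n|\mathcal D|+1)^{|X|}$, so $|\mathcal D|=O(\log^2n)$. By maximality, every element of $\mathcal S$ is a combination of elements of $\mathcal D$ with coefficients in $\{0,1,-1\}$.

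Call the vectors $y-a(y)$ for $y\in Y$, and $\pm d$ for $d\in\mathcal D$, the *tasks*. By (2) and (7), their norms sum to $O(\log^{-2}n)$. Every $Y'$ as in property 3 is the sum of the tasks $y-a(y)$ with $y\in Y'$ and some of the tasks $\pm d$.

For each task $\xi$, take a signed sum of cells of least cost equal to $\xi$, and take vertex-disjoint copies of these cells. For each $v\in V$, identify as many disjoint pairs as possible, each consisting of a copy of $v$ in a positive cell and a copy of $v$ in a negative cell. Call the unpaired copies *ports*. There are $|\xi_v|$ ports over $v$, all with the sign of $\xi_v$.

The positive cells form a matching that covers the paired vertices and the positive ports. The negative cells form a matching that covers the paired vertices and the negative ports. Use disjoint copies for different tasks, and let $\pi$ send each copy to its original. Let $y^*$ be the positive port over $y$ in the task $y-a(y)$. All other ports lie over $X$.

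Given $Y'$, use the positive matching for each task in its representation, and the negative matching for every other task. This covers all paired vertices, and it covers $y^*$ exactly when $y\in Y'$. For $x\in X$, the chosen tasks have $x$-coordinates summing to zero. So the number of uncovered ports over $x$ equals the total number $b_x$ of positive ports over $x$, whatever $Y'$ is.

It remains to cover any $b_x$ of the ports over $x$. Take the graph from (M), with $h$ equal to the number of ports over $x$ or to a sufficiently large constant, whichever is larger. Identify these ports with distinct vertices of $J'$. Keep $h-b_x$ further vertices of $J'$ and delete the rest.

Choose a cheap cell $\{x,x',x''\}$. Map $J$ and the remaining vertices of $J'$ to $x$. Replace each vertex of $I$ by two vertices, mapped to $x'$ and $x''$, so that every edge becomes a triple. By (M), any $b_x$ ports over $x$, together with all the new vertices, form the vertex set of a matching.

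Do this for every $x\in X$. This adds $O(n^{0.95}\log^2n)$ cheap edges, whose total cost is $o(\log^{-2}n)$. ∎

### Realising the template

Call an edge of $T$ cheap or dear according to its image. There are $O(N_0/\log^2n)$ dear edges and $O(N_1/\log^2n)$ cheap edges. For a frame over a dear cell, "good" will mean $(N_0,Z_0)$-good. For a frame over a cheap cell, it will mean $(N_1,Z')$-good.

We assign to each $w\in V(T)$ a link pair $P_w$ of $\pi(w)$, one vertex at a time. Each pair must avoid $Y\cup Z_0$ and all vertices reserved so far. We maintain the following invariant.

> If $j$ vertices of an edge have been assigned pairs, then at most a proportion $1000^j\eta$ of the completions to a frame are not good.

This holds initially by Lemma 6. By Markov's inequality, each edge at $w$ rules out at most $n/1000$ choices of $P_w$. The vertices to be avoided always rule out $o(n)$ choices. So a choice is always available. Since $1000^3\eta<1$, every edge ends with a good frame.

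We proceed in the following order.

1. Assign pairs to the vertices of the dear edges. Then greedily choose absorbers for the frames of the dear edges, disjoint from each other, from these pairs and from $Z_0$. The set $F$ of all vertices used has size $O(N_0/\log n)$, so goodness permits these choices.
2. Apply Lemma 8 to $Z_0$ and $F$. Reserve the vertices of the resulting matching $M$.
3. Assign the remaining pairs. Then greedily choose absorbers for the frames of the cheap edges, avoiding $Y$, $V(M)$, all assigned pairs and all earlier absorbers. Only $O(N_1/\log n)$ vertices must be avoided, so this is also possible.

Put $Y_0=Y\setminus(F\cup V(M))$. Let $Q$ be the union of all the absorbers, the pairs $P_w$ for $w\in U$, and the cells $\{y\}\cup P_{y^*}$ for $y\in Y_0$. This is a disjoint union. It has size $o(n)$, and it avoids $V(M)\supseteq Z_0$. We claim that
$$Q\setminus Y'\text{ is matchable whenever }Y'\subseteq Y_0\text{ and }Y'\in\Lambda.\tag{8}$$

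To see this, take the matching of $T$ given by Lemma 10 for $Y'$. For each of its edges, match the absorber together with the three pairs. Match every other absorber on its own. Finally, use the cells $\{y\}\cup P_{y^*}$ for $y\in Y_0\setminus Y'$.

### Completing the transversal

Let $R=V\setminus(V(M)\cup Q)$. Lemma 8 gives $V\setminus V(M)\in\Lambda$, and (8) with $Y'=\emptyset$ gives $Q\in\Lambda$. Hence $R\in\Lambda$, and in particular $R$ is balanced.

By Lemma 9, a matching in $L[R]$ covers all but $n^{0.7}$ vertices of $R$. Every vertex has at least $n^{0.8}/3$ link pairs in $Y_0$. So we can cover the remaining vertices of $R$ greedily with disjoint link pairs in $Y_0$.

We obtain a matching with vertex set $R\cup Y'$ for some $Y'\subseteq Y_0$. Its cells avoid $Z_0$, so $R\cup Y'\in\Lambda$. Therefore $Y'\in\Lambda$, and (8) matches $Q\setminus Y'$. These two matchings and $M$ form a transversal. This proves Theorem 1. ∎

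## 7. The corollaries and the remaining case

**Proof of Corollary 2.** Alternative (a) requires $n$ to be even. In alternative (b), number the rows and columns by $f$ and the symbols by $-f$. ∎

**Proof of Corollary 3.** We use two facts from [vLW]. The number of Latin squares of order $q$ is $((1+o(1))q/e^2)^{q^2}$. By Brégman's theorem, a bipartite graph whose degrees on one side are $d_1,\dots,d_n$ has at most $\prod_i(d_i!)^{1/d_i}$ perfect matchings.

Apply Theorem 1 with an arbitrarily small $\varepsilon'<\varepsilon$. There are $e^{o(n^2)}$ choices for $Z$, for $f$, and for the cells meeting $Z$. In case (b), every other entry has $O(n^{2/3+\varepsilon'})$ possible values. So these squares form a proportion at most $n^{-(1/3-\varepsilon'-o(1))n^2}$. This settles odd $n$.

In case (a), put $q=n/m$ and $z=\lceil n^{1/3}\rceil=o(q)$. Fill the rows outside $Z$ one at a time. Suppose that $j$ earlier such rows have the same label as the current row. Then each column outside $Z$ has at most $q+z-j$ available symbols. By Brégman's theorem, the number of squares is at most
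$$e^{o(n^2)}\prod_{j=0}^{q-1}\Big((1+o(1))\frac{q+z-j}{e}\Big)^{mn}=\Big((1+o(1))\frac q{e^2}\Big)^{n^2}.$$

Conversely, fix $f$ as in (a) and take $Z=\emptyset$. Filling the $m^2$ blocks with arbitrary Latin squares of order $q$ gives $((1+o(1))q/e^2)^{n^2}$ squares with no transversal, as in [CW]. Dividing by the total number of Latin squares completes the proof. ∎

**Proof of Corollary 4.** Suppose that $L$ has no transversal, and apply Theorem 1 with $\varepsilon/3$. In case (a), put $\theta=f/m$. In either case, the function
$$g(r,c)=e^{2\pi i(\theta(r)-\theta(c))}$$
has mean $o(1)$ and variance $1-o(1)$.

One step of the chain changes $g$ by $O(n^{-1/3+\varepsilon/3})$, unless one of the five vertices involved lies in $Z$. From the uniform distribution, that event has probability $O(n^{-2/3})$. The chain is symmetric, so its spectral gap is $O(n^{-2/3+2\varepsilon/3})$, a contradiction. ∎

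**The remaining case.** For odd orders divisible by $3$, Egan and Wanless [EW] and Luria [Lu] constructed squares in which every transversal must avoid a constant proportion of the cells in a prescribed way. A similar phenomenon occurs for every odd order $n=2m+1$.

Let each part be $(\{1,\dots,m\}\times\mathbb Z_2)\cup\{\infty\}$. Give $(x,i)$ weight $x$, and give $\infty$ weight $0$. Declare $((x,i),(y,j),(z,k))$ to be a cell in each of the following cases, where congruences are modulo $2$:

- *low:* $x+y+z=m+1$, with $i+j\equiv x$ and $j+k\equiv y$;
- *high:* $x+y+z=m+2$, with $i+j\equiv x+1$ and $j+k\equiv y+1$;
- $x+y+z=2m+2$, with $i+j+k\equiv0$.

These cells cover each pair of finite vertices in different parts exactly once, except for a perfect matching of pairs of weight $m+1$ between each two parts. Complete those pairs with $\infty$, and add the cell $(\infty,\infty,\infty)$. The result is a Latin square. It satisfies (b) with errors $O(1/n)$, taking $\theta$ to be the weight divided by $m+1$.

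The total weight is $3m(m+1)$. So the number of high cells in a transversal is divisible by $m+1$, and is therefore $0$ or $m+1$. In the second case the other $m$ cells have total weight $(2m-2)(m+1)$, so at most two of them are low.

The high cells and the low cells each make up about a quarter of the square. Yet every transversal avoids one of the two classes almost entirely. A matching spread evenly over the cells, as in Lemma 9, cannot be repaired locally in such a square. Proving Ryser's conjecture under alternative (b) therefore needs an additional idea.
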